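\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\ed}{\mathrm d}
\newcommand{\nnn}{\mathbf n}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\D}{\mathrm D}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Analyticity at the Kolmogorov scale]{Analyticity at the Kolmogorov scale for the 3D Navier--Stokes equations}
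\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suitable weak solutions of the 3D Navier--Stokes system are considered in the whole space, in a Torus, in a Rectangle under Lions boundary conditions, and inside a bounded domain with impermeable walls. The inverse fourth power of the local radius of space analyticity is proven to be bounded in $L^1$ by the energy dissipation. In the Torus its mean is comparable with $\lambda^{-4}$, where $\lambda$ is the Kolmogorov length, uniformly in the Reynolds number. The endpoint regularity $\nabla^2u\in L^{4/3}_{\rm loc}$ follows as a corollary.
\end{abstract}

\maketitle

{\tiny\tableofcontents}

\section{Introduction}

Consider an incompressible fluid filling a three-dimensional region $\Omega$, which may be the whole space, a flat torus, or a bounded domain with boundary $\Gamma$ and unit normal $\nnn$. In $(0,T)\times\Omega$ its velocity $u$ and pressure $p$ solve
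\begin{equation}\label{NS}
\p_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla p=f,\qquad \diver u=0,\qquad u\cdot\nnn|_\Gamma=0,
\end{equation}
where $\nu>0$ is the viscosity and $f$ is a given force, analytic in space. When $\Gamma\neq\emptyset$ a second boundary condition is prescribed, for instance of no-slip, Lions or Navier type.

Foias and Temam~\cite{FT89} proved that strong periodic solutions belong to a Gevrey class $\D(A^{1/2}e^{\sigma A^{1/2}})$, where $A$ is the Stokes operator. Their Fourier coefficients therefore decay like $e^{-\sigma|k|}$. The method was carried to the Sphere in~\cite{CRT99}. Phan and Rodrigues~\cite{PR16} carried it to the Rectangle, the Cylinder and the Hemisphere under Lions boundary conditions.

The physical question behind these results is the size of the radius of analyticity~$\sigma$. Kolmogorov's theory predicts that a three-dimensional flow has no structure below the length
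\[
\lambda=(\nu^3/\varepsilon)^{1/4},
\]
where $\varepsilon$ is the mean of $\nu|\nabla u|^2$. It follows heuristically that a flow in a box of side $L$ has $(L/\lambda)^3$ degrees of freedom~\cite{LL87}. The rigorous estimates are far from this prediction. Doering and Titi~\cite{DT95} obtained $\sigma\gtrsim L(\lambda/L)^4$, with the largest instantaneous dissipation in place of $\varepsilon$. Biswas, Jolly, Martinez and Titi~\cite{BJMT14} lowered the exponent from $4$ to $59/24$, with high probability, assuming that Kolmogorov's energy spectrum holds. The estimate in~\cite{HKR90} has the expected form, but it involves the supremum of $|\nabla u|$, which is not known to be finite.

Our goal is to reach the exponent $1$ with no assumption on the size, the regularity or the spectrum of the flow. For this we measure the radius of analyticity $\rho(t,x)$ at each point; see~\eqref{rho}. We prove that every suitable weak solution satisfies
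\begin{equation}\label{intro}
\iint_{\{\rho<c\ell\}}\rho^{-4}\,\ed x\,\ed t\le \frac{C}{\nu^2}\int_0^T\!\!\int_\Omega|\nabla u|^2\,\ed x\,\ed t .
\end{equation}
Here $\ell$ is the least of $\sqrt{\nu t}$, the distance to $\Gamma$, and a length attached to the force. The boundary conditions enter only through $u\cdot\nnn=0$. In the Torus, with a steady large-scale force, the long time means then obey
\[
\lambda^{-4}\le\langle\rho^{-4}\rangle\le C\lambda^{-4}
\]
uniformly in the Reynolds number. Moreover, on average $C(L/\lambda)^3$ cubes suffice to approximate the flow by piecewise polynomials of degree $m$, with relative error $C4^{-m}$ in the dissipation norm.

Estimate~\eqref{intro} also settles an endpoint question on second derivatives. Constantin~\cite{Con90} showed that $\nabla^2u\in L^q$ for $q<\frac43$, and P.-L.~Lions~\cite{Lio96} improved this to the weak space $L^{4/3,\infty}$. Vasseur~\cite{Vas10} and Choi and Vasseur~\cite{CV14} treated derivatives of any fixed order $n$, reaching $L^{4/(n+1),\infty}_{\rm loc}$. Vasseur and Yang~\cite{VY21} obtained the Lorentz spaces $L^{4/3,q}_{\rm loc}$ with $q>\frac43$. Yang~\cite{Yan23} proved weak-type bounds for a regularity scale, in a form that we have followed in~\eqref{intro}. To our knowledge, the strong estimate had remained open. From~\eqref{intro} we get
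\[
\nabla^2u\in L^{4/3}_{\rm loc}\qquad\text{and}\qquad \nabla^nu\in L^{4/(n+1)}_{\rm loc}\quad\text{for all }n,
\]
with the analytic dependence on $n$.

As in~\cite{Vas10}, we apply a local regularity criterion along the trajectories of the mollified velocity. A criterion that needs $\nabla u$ to be small in $L^2$ charges the whole dissipation to each dyadic scale, and so gives only a weak-type bound. The main new step is a criterion that needs smallness only in $L^{7/4}$ and involves no pressure (Theorem~\ref{T:local}). The difficulty is that $u\otimes u$ is then not controlled in $L^1$ in time. We overcome it by working modulo harmonic gradients on a nested family of balls, with the local pressure projection of Wolf~\cite{Wol17}. The absorption of cubic terms by iteration over radii comes from~\cite{GP17,HWZ19,WWZ19}, and the compactness argument from~\cite{Lin98}. The one-scale criteria in these papers and in~\cite{Kwo23} involve either the pressure or a time exponent larger than $2$. The fact that different scales draw on different parts of the dissipation was used in~\cite{LR24} to refine the partial regularity theorem of~\cite{CKN82}. For local analyticity under stronger hypotheses we refer to~\cite{Kah69,BGK15}.

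\medskip
The remaining sections are arranged as follows. Section~\ref{S:prelim} contains the assumptions and the tools concerning the pressure. In Section~\ref{S:main} we state and prove the main theorem. Section~\ref{S:means} deals with long time means in the Torus, and Section~\ref{S:examples} with the other domains. Two computations are left to the Appendix.

\medskip\noindent
{\bf Notation.} We write $B_r(x)$ for the open ball in $\R^3$, and set $B_r\coloneqq B_r(0)$ and $Q_r\coloneqq(-r^2,0)\times B_r$. The norm of $L^b$ in space is $\|\cdot\|_b$, and that of $L^a_tL^b_x(Q)$ is $\|\cdot\|_{a,b;Q}$. We omit $Q$ when it is clear. By $|\nabla^ng|$ we mean the Euclidean norm of the array of all derivatives $\p_{i_1}\cdots\p_{i_n}g$, so that
\[
|\nabla^n(g_1g_2)|\le\sum_{j=0}^n\binom nj|\nabla^jg_1||\nabla^{n-j}g_2|.
\]
The vorticity is $\omega\coloneqq\curl u$. We fix a radial function $\phi\in C_c^\infty(B_{1/2})$, with $\phi\ge0$ and $\int\phi=1$, and put $\phi_r\coloneqq r^{-3}\phi(\cdot/r)$. Functions on a torus are identified with periodic functions on $\R^3$. The letters $c$ and $C$ denote positive constants, which are absolute unless we say otherwise.

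\section{Preliminaries}\label{S:prelim}

\subsection{Suitable weak solutions}
Let $O\subset\R\times\R^3$ be bounded and open, and let $f\in L^\infty(O)$. Following~\cite{CKN82,Lin98}, we call $(u,p)$ \emph{suitable in $O$} if $u\in L^\infty_tL^2_x(O)$, $\nabla u\in L^2(O)$, $p\in L^{3/2}(O)$, and both the differential equations in~\eqref{NS} and the local energy inequality
\begin{equation}\label{LEI}
\p_t\frac{|u|^2}2+\diver\Bigl(\frac{|u|^2}2u+pu\Bigr)-\nu\Delta\frac{|u|^2}2+\nu|\nabla u|^2\le f\cdot u
\end{equation}
hold in the sense of distributions. If $O=I\times B$ is a cylinder, then $\p_tu\in L^{3/2}(I,W^{-1,3/2}(B))$. We always take the representative of $u$ that is weakly continuous from $\overline I$ into $L^2(B)$.

\begin{assumption}\label{A:dom}
The domain $\Omega$ is $\R^3$, a flat three-dimensional torus, or a bounded domain of $\R^3$ of class $C^2$.
\end{assumption}

\begin{assumption}\label{A:sol}
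The pair $(u,p)$ is suitable in every cylinder compactly contained in $(0,T)\times\Omega$. Further, $u\in L^\infty((0,T),L^2(\Omega))\cap L^2((0,T),H^1(\Omega))$, and $u\cdot\nnn=0$ on $\Gamma$.
\end{assumption}

\begin{assumption}\label{A:force}
The force $f$ is locally bounded, and there is $\ell_f\in(0,+\infty]$ such that $|\nabla^nf|\le\nu^2\,n!\,\ell_f^{-n-3}$ in $(0,T)\times\Omega$ for all $n\ge1$.
\end{assumption}

\subsection{Some auxiliary results}\label{sS:aux}
In this subsection $\nu=1$.

Let $r\in[\frac12,1]$, $1<b<\infty$ and $G\in W^{-1,b}(B_r)$. The Stokes problem
\[
-\Delta U+\nabla q=G,\qquad\diver U=0,\qquad U|_{\p B_r}=0,\qquad\int_{B_r}q=0
\]
has a unique solution $(U,q)\in W^{1,b}\times L^b$. As in~\cite{Wol17}, we set $\PP_rG\coloneqq q$. The classical estimates~\cite[Theorem~IV.6.1]{Gal11} and scaling give
\begin{equation}\label{stokes}
\|\PP_rG\|_{W^{k+1,b}(B_r)}\le C_b\|G\|_{W^{k,b}(B_r)},\qquad k\in\{-1,0,1\}.
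\end{equation}
By uniqueness, $\PP_r\nabla q$ equals $q$ minus its mean. If $\diver G=0$, then $\PP_rG$ is harmonic.

\begin{lemma}\label{L:sub}
Let $(u,p)$ be suitable in $I\times B$. Let $H\in L^\infty(I,L^2(B))$ be harmonic in $x$, with $\p_tH\in L^{3/2}(I\times B)$. Set
\[
h\coloneqq\nabla H,\quad v\coloneqq u-h,\quad\pi\coloneqq p+\p_tH+\tfrac12|h|^2,\quad\Theta\coloneqq v\otimes u+h\otimes v.
\]
Then, in the sense of distributions,
\begin{gather}
\p_tv-\Delta v+\diver\Theta+\nabla\pi=f,\label{eqv}\\
\p_t\frac{|v|^2}2+\diver\Bigl(\frac{|v|^2}2u+\pi v\Bigr)-\Delta\frac{|v|^2}2+|\nabla v|^2\le f\cdot v-v\cdot(v\cdot\nabla)h.\label{LEIv}
\end{gather}
\end{lemma}

\begin{lemma}\label{L:frame}
Let $X\in W^{2,3/2}((t_0-r^2,t_0),\R^3)$, and let $(u,p)$ be suitable in the tube $\{(t,x)\mid t_0-r^2<t<t_0,\ |x-X(t)|<r\}$. With $t=t_0+r^2s$ and $x=X(t)+ry$, put
\begin{equation}\label{frame}
\tilde u(s,y)\coloneqq r\bigl(u(t,x)-\dot X(t)\bigr),\qquad\tilde f(s,y)\coloneqq r^3f(t,x).
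\end{equation}
Then, for some pressure, $\tilde u$ is suitable in $Q_1$ with force $\tilde f$. This remains true if a bounded function of $s$ alone is subtracted from $\tilde f$.
\end{lemma}

Both lemmas are proven in the Appendix.

Now let $(u,p)$ be suitable in $Q_1$. For $r\in[\frac12,1]$ we split the velocity in $B_r$ as
\[
u=v_r+h_r,\qquad h_r\coloneqq\nabla\PP_ru .
\]
The field $h_r$ is a harmonic gradient, so $\diver v_r=0$ and $\curl v_r=\omega$. The operator $1-\nabla\PP_r$ annihilates gradients, hence
\begin{equation}\label{nested}
v_r=(1-\nabla\PP_r)v_R\qquad\text{for }r\le R\le1.
\end{equation}
By~\eqref{stokes}, $v_r$ and $h_r$ belong to $L^\infty_tL^2_x\cap L^2_tH^1_x$ and $\p_t\PP_ru\in L^{3/2}$. Thus Lemma~\ref{L:sub} applies with $H=\PP_ru$. We apply $\PP_r$ to~\eqref{eqv} and use $\PP_rv_r=0$. This gives, up to a function of time,
\begin{equation}\label{pi}
\pi=\PP_r(\Delta v_r+f)-\PP_r\diver\Theta.
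\end{equation}
It is essential that $\Theta$ does not contain $h_r\otimes h_r$. Since $\frac14+\frac38=\frac58$, we obtain at almost every time
\begin{equation}\label{piest}
\begin{aligned}
\|\PP_r(\Delta v_r+f)\|_2&\le C(\|\nabla v_r\|_2+\|f\|_2),\\
\|\Theta\|_{8/5}+\|\PP_r\diver\Theta\|_{8/5}&\le C\|u\|_4\|v_r\|_{8/3},
\end{aligned}
\end{equation}
where all norms are taken in $B_r$.

\section{The local radius of analyticity}\label{S:main}

\subsection{The radius and main theorem}
Let $u$ satisfy Assumption~\ref{A:sol}. We define $\rho(t,x)\in[0,+\infty]$ as the supremum of the numbers $r>0$ such that $B_r(x)\subseteq\Omega$ and
\begin{equation}\label{rho}
\|\nabla^nu(t)\|_{L^\infty(B_r(x))}\le\nu\,n!\,r^{-n-1}\qquad\text{for all }n\ge1,
\end{equation}
with $\sup\emptyset\coloneqq0$. On a torus the inclusion is no restriction. If~\eqref{rho} holds, then $u(t)$ is the sum of its Taylor series in $B_r(x)$. The normalization says that the local Reynolds number at scale $r$ is at most of order one.

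If~\eqref{rho} holds for $(x,r)$, then it holds for $(y,r-|x-y|)$ whenever $|x-y|<r$. Hence $\rho(t,\cdot)$ is $1$-Lipschitz, unless it is identically $+\infty$. By the weak continuity of $u$, the function $\rho$ is upper semicontinuous, and so measurable. We set
\[
\ell(t,x)\coloneqq\min\{\sqrt{\nu t},\ \dist(x,\Gamma),\ \ell_f\},\qquad\dist(x,\emptyset)\coloneqq+\infty .
\]

\begin{theorem}\label{T:main}
Let Assumptions~\ref{A:dom}, \ref{A:sol} and~\ref{A:force} hold. Then
\begin{equation}\label{main}
\iint_{\{\rho<c\ell\}}\rho^{-4}\,\ed x\,\ed t\le\frac C{\nu^2}\int_0^T\!\!\int_\Omega|\nabla u|^2\,\ed x\,\ed t .
\end{equation}
The constants $c$ and $C$ are absolute if $\Gamma=\emptyset$, and depend only on $\Omega$ otherwise.
\end{theorem}

\begin{remark}\label{R:sharp}
The case $n=1$ of~\eqref{rho} gives $\rho^{-4}\ge\nu^{-2}|\nabla u|^2$. Thus the right-hand side of~\eqref{main} has the correct size.
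\end{remark}

\begin{corollary}\label{C:der}
Under the same assumptions, $u(t)$ is analytic in $\Omega$ for almost every $t$. For all $n\ge1$,
\[
\iint_{E_n}\Bigl(\frac{|\nabla^nu|}{\nu\,n!}\Bigr)^{\frac4{n+1}}\ed x\,\ed t\le\frac C{\nu^2}\int_0^T\!\!\int_\Omega|\nabla u|^2\,\ed x\,\ed t,
\]
where $E_n\coloneqq\{|\nabla^nu|>\nu\,n!\,(c\ell)^{-n-1}\}$ and the constants do not depend on $n$. In particular, $\nabla^2u\in L^{4/3}_{\rm loc}((0,T)\times\Omega)$.
\end{corollary}

\begin{proof}
For almost every $t$, the function $\rho(t,\cdot)^{-4}$ is locally integrable. Then $\rho(t,\cdot)$ has no zero $x_0$, since otherwise $\rho(t,x)\le|x-x_0|$. Finally, $|\nabla^nu|\le\nu\,n!\,\rho^{-n-1}$, and so $E_n\subseteq\{\rho<c\ell\}$.
\end{proof}

Theorem~\ref{T:main} is proven in Section~\ref{sS:global}. It rests on the following criterion, which is proven in Section~\ref{sS:local}.

\begin{theorem}\label{T:local}
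There are absolute constants $\eta\in(0,1)$ and $K_0\ge1$ with the following property. Let $(u,p)$ be suitable in $Q_1$, with $\nu=1$, and suppose that
\[
\|u\|_{7/4,4;Q_1}\le\eta,\qquad|\nabla^nf|\le\eta\,n!\quad\text{in }Q_1\text{ for all }n\ge0.
\]
Then, for all $t\in(-\frac1{256},0]$ and all $n\ge1$,
\[
\|\nabla^nu(t)\|_{L^\infty(B_{1/16})}\le K_0^n\,n!\,\bigl(1+\|u(t)\|_{L^2(B_1)}\bigr).
\]
\end{theorem}

The last factor cannot be removed, as the potential flows $u=a(t)\nabla H(x)$, with $H$ harmonic, show.

\subsection{Some preliminary results}\label{sS:prel}
Here $\nu=1$ and $(u,p)$ is suitable in $Q_1$, with force $f\in L^\infty_tW^{1,\infty}_x(Q_1)$. We use the quantities
\begin{gather*}
F\coloneqq\|f\|_{L^\infty_tW^{1,\infty}_x(Q_1)},\qquad N\coloneqq\|u\|_{7/4,4;Q_1}+F,\qquad D\coloneqq\|v_1\|_{7/4,4;Q_1}+F,\\
\EE(r)\coloneqq\|v_r\|_{\infty,2;Q_r}^2+\|\nabla v_r\|_{2,2;Q_r}^2 .
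\end{gather*}
By~\eqref{stokes} we have $D\le CN$. Also, $\EE$ is bounded on $[\frac12,1]$, although at this stage the bound depends on the solution.

\begin{lemma}\label{L:cacc}
If $N\le1$, then $\EE(\frac34)\le CD^2$.
\end{lemma}

\begin{proof}
Let $\frac34\le r<R\le1$ and $\delta\coloneqq R-r$. In this proof we write $v\coloneqq v_R$ and $h\coloneqq h_R$, and norms are taken in $Q_R$. Put $Z\coloneqq\|v\|_{14/3,8/3}$.

From $\|v\|_{8/3}\le\|v\|_2^{5/8}\|v\|_6^{3/8}$ we get $\|v\|_{16/3,8/3}\le C\EE(R)^{1/2}$. From~\eqref{nested} we get $\|v\|_{7/4,4}\le CD$. Since $\frac74<\frac{14}3<\frac{16}3$, interpolation in time yields
\begin{equation}\label{Z}
Z\le C\EE(R)^{1/2},\qquad Z\le CD^\gamma\EE(R)^{(1-\gamma)/2},\qquad\gamma\coloneqq\tfrac3{43}.
\end{equation}

We test~\eqref{LEIv} with a function $\chi$ with values in $[0,1]$ that equals $1$ on $Q_r$ and is supported in $(-R^2,0]\times B_{r+\delta/2}$. We choose it so that $|\p_t\chi|+|\nabla\chi|+|\Delta\chi|\le C\delta^{-2}$. Since $h$ is harmonic, $|\nabla h|\le C\delta^{-2}\|u(t)\|_4$ on the support of $\chi$. We use H\"older's inequality, with $\frac47+2\cdot\frac3{14}=1$ in time and $\frac14+2\cdot\frac38=1$ in space. Together with~\eqref{pi} and~\eqref{piest}, it gives
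\begin{align*}
\iint\Bigl(|v|^2\bigl(|\p_t\chi|+|\Delta\chi|\bigr)+|u||v|^2|\nabla\chi|+|\nabla h||v|^2\chi\Bigr)&\le C\delta^{-2}(1+N)Z^2,\\
\iint\Bigl(|\pi||v||\nabla\chi|+|f||v|\chi\Bigr)&\le C\delta^{-2}\bigl(NZ+\EE(R)^{1/2}+F\bigr)Z .
\end{align*}
The function of time omitted in~\eqref{pi} does not contribute, because $\diver v=0$.

Thus $\|v\|^2_{\infty,2;Q_r}+\|\nabla v\|^2_{2,2;Q_r}$ is bounded by a multiple of the sum of the right-hand sides. By~\eqref{nested} and~\eqref{stokes}, so is $\EE(r)$. From~\eqref{Z} and Young's inequality we obtain
\[
\EE(r)\le C\delta^{-2}\bigl(D^\gamma\EE(R)^{1-\gamma/2}+D^2\bigr)\le\tfrac12\EE(R)+C(R-r)^{-4/\gamma}D^2 .
\]
We iterate this inequality along the radii $r_k=1-\frac14\kappa^k$, where $\kappa\in(0,1)$ is fixed with $\kappa^{-4/\gamma}<2$. Since $\EE$ is bounded, the claim follows.
\end{proof}

From now until the end of Section~\ref{sS:local} we write
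\[
v\coloneqq v_{3/4},\qquad h\coloneqq h_{3/4}.
\]
By the interior estimates for harmonic functions, there is an absolute constant $K\ge1$ such that
\begin{equation}\label{harm}
|\nabla^jh(t,x)|\le a(t)K^jj!\quad\text{for }x\in B_{1/2},\ j\ge0,\qquad a(t)\coloneqq K\|u(t)\|_{L^2(B_1)} .
\end{equation}
The function $a$ is bounded, and $\|a\|_{L^{7/4}}\le CN$. Only the latter bound will enter the constants.

\begin{lemma}\label{L:approx}
There is an absolute constant $C_1$ with the following property. For each $\delta>0$ there is $\eta_\delta>0$ such that, if $N\le\eta_\delta$, then some vector field $V$ satisfies
\[
\|V\|_{L^\infty_tW^{1,\infty}_x(Q_{1/2})}\le C_1D,\qquad\|v-V\|_{7/4,4;Q_{1/2}}\le\delta D.
\]
\end{lemma}

\begin{proof}
If $D=0$ we take $V=0$. Consider a sequence of solutions with $N^k\to0$ and $D^k>0$, and put $w^k\coloneqq v^k/D^k$. By Lemma~\ref{L:cacc}, $w^k$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x(Q_{3/4})$ by an absolute constant. By~\eqref{piest}, $\|\Theta^k/D^k\|_{1,8/5}\le CN^k\to0$. By~\eqref{eqv}, \eqref{pi} and~\eqref{piest}, $\p_tw^k$ is bounded in $L^1_tW^{-1,8/5}_x(Q_{3/4})$.

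The Aubin--Lions--Simon lemma~\cite[Corollary~4]{Sim87} provides a subsequence such that $w^k\to w$ in $L^2_tL^4_x(Q_{3/4})$. We may also suppose that $f^k/D^k$ converges weakly-$*$ to some $g$, with $\|g\|_{L^\infty_tW^{1,\infty}_x}\le1$. Taking the curl of~\eqref{eqv} and passing to the limit, we find
\[
(\p_t-\Delta)\curl w=\curl g .
\]
The interior estimates for the heat equation give $|\nabla\curl w|\le C$ in $Q_{5/8}$. Now $-\Delta w=\curl\curl w$ and $\|w\|_{\infty,2}\le C$. Hence $\|w\|_{L^\infty_tW^{1,\infty}_x(Q_{1/2})}\le C_1$, with $C_1$ absolute.

If the lemma were false for this $C_1$ and some $\delta$, we could apply the above to a sequence of counterexamples. The choice $V=D^kw$, with $k$ large, would then give a contradiction.
\end{proof}

\begin{lemma}\label{L:decay}
There are absolute constants $\theta\in(0,\frac18]$ and $\eta_0\in(0,1]$ with the following property. Let $N\le\eta_0$ and $(t_0,x_0)\in(-\frac1{16},0]\times B_{1/4}$. Then there is a curve $X$, with $X(t_0)=x_0$, such that the solution~\eqref{frame} with $r=\theta$ is suitable in $Q_1$ and its quantities satisfy
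\[
\tilde N\le N,\qquad\tilde D\le\theta^{3/2}D .
\]
\end{lemma}

\begin{proof}
Let $X$ solve $\dot X=h(t,X)$ on $[t_0-\theta^2,t_0]$, with $X(t_0)=x_0$. By~\eqref{harm}, $|X(t)-x_0|\le CN\le\frac18$ if $\eta_0$ is small. The tube of radius $\theta$ around $X$ then lies in $Q_{1/2}$. Since $\p_th$ is harmonic, it belongs to $L^{3/2}_tL^\infty_x(Q_{1/2})$. Hence $X\in W^{2,3/2}$, and Lemma~\ref{L:frame} applies. Clearly $\tilde F\le\theta^3F$.

Take $V$ from Lemma~\ref{L:approx} with $\delta=\theta^3$, and write
\begin{equation}\label{split}
u-\dot X=\bigl(h-h(t,X)\bigr)+V(t,X)+\bigl(V-V(t,X)\bigr)+(v-V).
\end{equation}
The rescaling $g\mapsto\theta g(t_0+\theta^2s,X+\theta y)$ multiplies the norm of $L^{7/4}_tL^4_x$ in the tube by $\theta^{-25/28}\le\theta^{-1}$. In the tube, the first three terms in~\eqref{split} are bounded pointwise by $K\theta a(t)$, $CD$ and $C\theta D$. Therefore the four rescaled terms have norms in $L^{7/4}_tL^4_x(Q_1)$ at most
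\[
C\theta^{6/7}N,\qquad C\theta D,\qquad C\theta^2D,\qquad\theta^2D,
\]
respectively. Consequently $\tilde N\le C\theta^{6/7}N$. The first two terms are gradients, so they are annihilated by $1-\nabla\PP_1$. Hence $\tilde D\le C\theta^2D$. It remains to fix $\theta$ small, and then $\eta_0\le\eta_{\theta^3}$.
\end{proof}

\begin{proposition}\label{P:bdd}
If $N\le\eta_0$, then $\|v\|_{L^\infty(Q_{1/4})}\le CD$.
\end{proposition}

\begin{proof}
Fix $(t_0,x_0)\in Q_{1/4}$. We apply Lemma~\ref{L:decay} at this point, and then repeatedly at the point $(0,0)$ of each new solution. We obtain suitable solutions $u^k$ in $Q_1$, for $k\ge1$, with $N^k\le\eta_0$ and $D^k\le\theta^{3k/2}D$. For some constant vectors $b^k$ they satisfy
\[
u^k(0,y)=\theta^ku(t_0,x_0+\theta^ky)-b^k .
\]
By Lemma~\ref{L:cacc} and weak continuity in time, $u^k(0,\cdot)$ differs from a harmonic field by at most $CD^k$ in $L^2(B_{3/4})$.

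The function $\phi-\phi_\theta$ is radial and has zero integral. By the mean value property, it annihilates harmonic fields. Thus, with $r=\theta^k$,
\[
\bigl|(v*\phi_r-v*\phi_{\theta r})(t_0,x_0)\bigr|=\frac1r\Bigl|\int u^k(0,y)(\phi-\phi_\theta)(y)\,\ed y\Bigr|\le C\theta^{k/2}D .
\]
Also $|(v*\phi_\theta)(t_0,x_0)|\le CD$, by Lemma~\ref{L:cacc}. Summing over $k$, we find $|v(t_0,x_0)|\le CD$ whenever $x_0$ is a Lebesgue point of $v(t_0)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:local}}\label{sS:local}
We have $N\le C\eta$. For small $\eta$, Lemma~\ref{L:cacc} and Proposition~\ref{P:bdd} give
\begin{equation}\label{start}
\EE(\tfrac34)^{1/2}\le C\eta,\qquad\|v\|_{L^\infty(Q_{1/4})}\le1,\qquad\int_{-1}^0a\,\ed t\le\tfrac1{32}.
\end{equation}
In particular $u=v+h$ is bounded in $Q_{1/4}$. By Serrin's interior regularity argument (\cite{Ser62}; see~\cite[Chapter~13]{Lem16} for the forced system), all space derivatives of $u$ are locally bounded in $Q_{1/4}$. We use this only to know that the norms below are finite.

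We work in $Q\coloneqq(-\frac1{64},t_1)\times B_{1/8}$, where $t_1<0$ is arbitrary. The vorticity solves
\begin{equation}\label{vort}
\p_t\omega+(h\cdot\nabla)\omega-\Delta\omega=(\omega\cdot\nabla)h+\curl(f-\omega\times v).
\end{equation}
The drift $h$ is not controlled in $L^2$ in time, so it cannot be absorbed by the viscosity. We absorb it with a shrinking weight, as is usual for the Euler equations~\cite{LO97}.

\subsubsection{The weights}
Let $\Lambda\ge1$ be a constant to be fixed later. Put
\[
\alpha(t)\coloneqq\int_{-1/64}^ta(s)\,\ed s,\qquad\psi(t,x)\coloneqq e^{-\Lambda\alpha(t)}\Bigl(\min\bigl\{t+\tfrac1{64},\ \tfrac18-|x|-\alpha(t)\bigr\}\Bigr)_+ .
\]
The function $\psi$ is Lipschitz and vanishes on the parabolic boundary of $Q$. It satisfies $0\le\psi\le1$ and $|\nabla\psi|\le1$. Since $|h|\le a$,
\begin{equation}\label{psi}
\p_t\psi+h\cdot\nabla\psi\le1-\Lambda a\psi\qquad\text{a.e. in }\{\psi>0\}.
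\end{equation}
Moreover, $\psi\ge\frac1{100}e^{-\Lambda/32}$ in $Q_{1/16}$.

Let $m_0\coloneqq0$, with $\psi^0\coloneqq1$, and let $m_n\coloneqq2n-1$ for $n\ge1$. With all norms taken in $Q$, define
\begin{align*}
x_n&\coloneqq\|\psi^{m_n}\nabla^nv\|_{\infty,2}+\|\psi^{m_n}\nabla^{n+1}v\|_{2,2},&&n\ge0,\\
z_n&\coloneqq\sqrt n\,\|a^{1/2}\psi^{m_n}\nabla^{n-1}\omega\|_{2,2},&&n\ge1,\\
y_n&\coloneqq\|\psi^{m_n}\nabla^{n-1}\omega\|_{\infty,2}+\|\psi^{m_n}\nabla^n\omega\|_{2,2}+\Lambda^{1/2}z_n,&&n\ge1.
\end{align*}
Finally, set $b_0\coloneqq x_0$ and $b_n\coloneqq x_n+y_n+nx_{n-1}$. By~\eqref{start}, $b_0\le C\eta$. In the next three steps the constants $C$ do not depend on $n$, $\Lambda$ or $t_1$.

\subsubsection{Elliptic estimates}
For compactly supported fields we have $\|\nabla w\|_2^2=\|\curl w\|_2^2+\|\diver w\|_2^2$. We apply this identity to $\psi^{m_n}$ times each derivative of $v$ of order $n-1$ or $n$. Since $m_n-1\ge m_{n-1}$, we find $x_n\le y_n+Cnx_{n-1}$. Hence
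\begin{equation}\label{ell}
b_n\le C(y_n+nb_{n-1}),\qquad n\ge1 .
\end{equation}
For $j\ge1$, Sobolev's inequality gives
\[
\|\psi^{m_j}\nabla^jv\|_{2,6}\le Cb_j,\qquad\|\psi^{2j+1}\nabla^jv\|_{\infty,6}\le Cb_{j+1}.
\]
Since $x_j\le b_{j+1}$, H\"older's inequality then gives
\[
\|\psi^{2j}\nabla^jv\|_{\infty,3}\le x_j^{1/2}\|\psi^{2j+1}\nabla^jv\|_{\infty,6}^{1/2}\le Cb_{j+1}.
\]

Let $J_n\coloneqq\nabla^{n-1}(f-\omega\times v)$. By Leibniz's rule,
\[
|J_n|\le\eta(n-1)!+C\sum_{j=0}^{n-1}\binom{n-1}j|\nabla^jv||\nabla^{n-j}v| .
\]
For $j=0$ we use $|v|\le1$. For $1\le j\le n-1$ we use $m_n=2j+m_{n-j}$ and the bounds above. We arrive at
\begin{equation}\label{J}
\|\psi^{m_n}J_n\|_{2,2}\le\eta(n-1)!+Cb_{n-1}+C\sum_{j=1}^{n-1}\binom{n-1}jb_{j+1}b_{n-j}.
\end{equation}

\subsubsection{Parabolic estimates}
Let $n\ge1$, $m\coloneqq m_n$ and $W\coloneqq\nabla^{n-1}\omega$. Differentiating~\eqref{vort}, we get
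\[
\p_tW+(h\cdot\nabla)W-\Delta W=G_n+\curl J_n,
\]
where $G_n\coloneqq\nabla^{n-1}((\omega\cdot\nabla)h)-[\nabla^{n-1},h\cdot\nabla]\omega$. By Leibniz's rule and~\eqref{harm},
\[
|G_n|\le\sum_{j=0}^{n-1}\binom n{j+1}|\nabla^{j+1}h||\nabla^{n-1-j}\omega|\le Ka\sum_{k=1}^n\frac{n!}{(k-1)!}K^{n-k}|\nabla^{k-1}\omega| .
\]
We multiply the equation by $\psi^{2m}W$ and integrate by parts. Using $\diver h=0$, inequality~\eqref{psi} and $n\le m\le2n$, we obtain
\begin{multline}\label{energy}
\frac12\frac{\ed}{\ed t}\|\psi^mW\|_2^2+\frac12\|\psi^m\nabla W\|_2^2+n\Lambda a\|\psi^mW\|_2^2\\
\le Cn^2\|\psi^{m-1}W\|_2^2+C\|\psi^mJ_n\|_2^2+\int\psi^{2m}|G_n||W|\,\ed x .
\end{multline}
We have $\|\psi^{m-1}W\|_{2,2}\le Cb_{n-1}$. Further, since $\sqrt{n/k}\le2^{n-k}$,
\[
\iint_Q\psi^{2m}|G_n||W|\le K\sum_{k=1}^n\frac{n!}{(k-1)!}K^{n-k}\frac{z_kz_n}{\sqrt{kn}}\le\frac{K}{\Lambda}\,y_n\sum_{k=1}^n\frac{(n-1)!}{(k-1)!}(2K)^{n-k}y_k .
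\]
We integrate~\eqref{energy} from $t=-\frac1{64}$, where $\psi=0$, to get a bound for $y_n$. Combining it with~\eqref{ell} and~\eqref{J}, we find
\begin{multline}\label{rec}
b_n\le C\Bigl(nb_{n-1}+\eta(n-1)!+\sum_{j=1}^{n-1}\binom{n-1}jb_{j+1}b_{n-j}\\
+\frac1\Lambda\sum_{k=1}^n\frac{(n-1)!}{(k-1)!}(2K)^{n-k}b_k\Bigr).
\end{multline}

\subsubsection{Summation}
Fix $M\ge1$ and consider the polynomial
\[
S(\tau)\coloneqq\sum_{n=1}^M\frac{\tau^{n-1}b_n}{(n-1)!}.
\]
For $0\le\tau\le\frac1{4K}$, we multiply~\eqref{rec} by $\tau^{n-1}/(n-1)!$ and sum over $n\le M$. This gives
\[
S\le C_2\bigl(\eta+\tau S+\Lambda^{-1}S+S^2\bigr).
\]
The case $n=1$ of~\eqref{rec} gives $b_1\le C_2(\eta+\Lambda^{-1}b_1)$. Here $C_2$ is absolute.

We now fix $\Lambda$ and $\tau_0\in(0,\frac1{4K}]$ so that $C_2(\tau_0+\Lambda^{-1})\le\frac12$. Then $S(0)=b_1\le2C_2\eta$, and $S\le2C_2(\eta+S^2)$ on $[0,\tau_0]$. If $16C_2^2\eta<1$, the last inequality prevents $S$ from taking the value $4C_2\eta$. By continuity, $S(\tau_0)\le4C_2\eta\le1$ for small $\eta$.

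Since $M$ and $t_1$ are arbitrary, we conclude that
\[
\|\psi^{2n-1}\nabla^nv\|_{\infty,2;Q_{1/8}}\le\tau_0^{1-n}(n-1)!\qquad\text{for all }n\ge1.
\]
The lower bound for $\psi$ and the embedding $H^2\subset L^\infty$ give $|\nabla^nv|\le C^nn!$ in $Q_{1/16}$. By weak continuity this holds at every time $t\in(-\frac1{256},0]$. Adding~\eqref{harm} completes the proof.\qed

\subsection{Proof of Theorem~\ref{T:main}}\label{sS:global}
Replacing $u$ by $\nu^{-1}u(t/\nu,x)$, we may suppose that $\nu=1$. If $\Gamma=\emptyset$, we put $g\coloneqq|\nabla u|$. If $\Gamma\ne\emptyset$, we put $g\coloneqq|\nabla u|+|u|$, we extend $u$ and $g$ by zero to $\R^3$, and we let the constants depend on $\Omega$. In that case the extension of $u$ is divergence free, because $u\cdot\nnn=0$. In both cases
\begin{equation}\label{g}
\iint g^2\le C\iint|\nabla u|^2,
\end{equation}
by Poincar\'e's inequality for fields tangent to $\Gamma$. We ignore the null set of times at which $u(t)\notin H^1(\Omega)$.

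\subsubsection{Good and bad points}
For $r>0$, the field $u*\phi_r$ is continuous, divergence free, and smooth in $x$ with bounded derivatives. Let $s\mapsto X_r(s;t,x)$ be its trajectory through $x$ at time $t$. The maps $x\mapsto X_r(s;t,x)$ preserve the measure. For $G\ge0$ and $r^2<t<T$, define
\begin{align*}
M_rG(t,x)&\coloneqq\frac1{|B_{8r}|}\int_{B_{8r}(x)}G(t,y)\,\ed y,\\
M_r^*G(t,x)&\coloneqq\frac1{r^2}\int_{t-r^2}^tM_rG(s,X_r(s;t,x))\,\ed s .
\end{align*}
By Fubini's theorem,
\begin{equation}\label{fub}
\int_{r^2}^T\!\!\int_\Omega(M_r+M_r^*)G\,\ed x\,\ed t\le2\iint G .
\end{equation}
Let $\mu>0$ be a small constant, to be fixed below. The set of \emph{bad points at scale $r$} is
\[
\mathcal B_r\coloneqq\bigl\{(t,x)\in(r^2,T)\times\Omega\bigm|(M_r+M_r^*)(g^{7/4})(t,x)>(\mu r^{-2})^{7/4}\bigr\}.
\]

\subsubsection{The measure of the bad sets}
Let $G_r$ equal $g^{7/4}$ where $g>\frac14\mu r^{-2}$, and zero elsewhere. Then $g^{7/4}\le G_r+\frac14(\mu r^{-2})^{7/4}$. Hence $(M_r+M_r^*)G_r>\frac12(\mu r^{-2})^{7/4}$ on $\mathcal B_r$. By~\eqref{fub},
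\[
|\mathcal B_r|\le4\mu^{-7/4}r^{7/2}\iint G_r .
\]
We sum over the dyadic numbers $r\in2^{\Z}$. Because $\frac74<2$, a convergent geometric series appears:
\begin{equation}\label{sum}
\sum_{r\in2^\Z}\frac{|\mathcal B_r|}{r^4}\le4\mu^{-7/4}\iint g^{7/4}\sum_{\substack{r\in2^\Z\\ r^{-2}<4g/\mu}}r^{-1/2}\le C\mu^{-2}\iint g^2 .
\end{equation}

\subsubsection{Trajectories of good points avoid the boundary}
Let $c_1\in(0,\frac14]$ be small, with $c_1^4\le\eta$. Suppose that
\begin{equation}\label{good}
r\le c_1\ell(t,x)\qquad\text{and}\qquad(t,x)\notin\mathcal B_r,
\end{equation}
and write $X(s)\coloneqq X_r(s;t,x)$. Assume in this step that $\Gamma\ne\emptyset$, and let $d\coloneqq\dist(\cdot,\Gamma)$. We claim that $d(X(s))>2r$ for all $s\in[t-r^2,t]$.

Choose $e\in C^1_c(\R^3,\R^3)$ equal to $\nabla d$ in an inner collar of $\Gamma$. The function $w\coloneqq e\cdot u(s)$ lies in $H^1_0(\Omega)$, and its extension by zero satisfies $|\nabla w|\le Cg$. Let $y\in\Omega$ with $2r\le d(y)\le4r$. Since $r\le c_1\diam\Omega$, for small $c_1$ the point $y$ lies in the collar and $w$ vanishes on a fixed fraction of $B_{8r}(y)$. Poincar\'e's inequality in this ball, together with $|e(y)-e(z)|\le Cr$ for $z\in B_r(y)$, yields
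\[
|\nabla d(y)\cdot(u*\phi_r)(s,y)|\le|(w*\phi_r)(y)|+Cr\,(|u|*\phi_r)(s,y)\le CrM_rg(s,y).
\]
Therefore, while $X$ is in the layer $\{2r\le d\le4r\}$, the total variation of $d(X(s))$ is at most
\[
Cr^3M_r^*g(t,x)\le Cr^3\bigl(M_r^*(g^{7/4})(t,x)\bigr)^{4/7}\le C\mu r .
\]
This is less than $r$ for small $\mu$. Since $d(x)\ge4r$, the claim follows.

\subsubsection{Good points are points of analyticity}
Under~\eqref{good}, the tube of radius $r$ around $X$, over $(t-r^2,t)$, is compactly contained in $(0,T)\times\Omega$. By~\eqref{NS}, $\p_t(u*\phi_r)$ is in $L^{3/2}$ in time, uniformly near the curve. Hence $X\in W^{2,3/2}$.

Let $\tilde u$ be given by Lemma~\ref{L:frame}, with $t_0=t$, and subtract from $\tilde f$ its value at $y=0$. Assumption~\ref{A:force} then gives $|\nabla^n\tilde f|\le c_1^4\,n!\le\eta\,n!$ for all $n\ge0$. Since $\dot X=(u*\phi_r)(\cdot,X)$, we have $\int\tilde u(s,y)\phi(y)\,\ed y=0$ for all $s$. Recall that $W^{1,7/4}(B_1)\subset L^4(B_1)$. The Poincar\'e--Sobolev inequality and~\eqref{good} give
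\begin{align*}
\|\tilde u\|_{7/4,4;Q_1}&\le Cr^2\bigl(M_r^*(g^{7/4})(t,x)\bigr)^{4/7}\le C\mu,\\
\|\tilde u(0)\|_{L^2(B_1)}&\le Cr^2\bigl(M_r(g^{7/4})(t,x)\bigr)^{4/7}\le C\mu .
\end{align*}
We fix $\mu$ so that $C\mu\le\eta$ as well. By Theorem~\ref{T:local},
\[
|\nabla^nu(t)|\le2K_0^n\,n!\,r^{-n-1}\quad\text{in }B_{r/16}(x),\qquad n\ge1 .
\]
That is, \eqref{good} implies $\rho(t,x)\ge c_2r$, where $c_2\coloneqq\min\{\frac1{16},\frac1{2K_0}\}$.

\subsubsection{End of the proof}
Put $c\coloneqq c_1c_2/2$. If $0<\rho(t,x)<c\ell(t,x)$, we choose $r\in2^\Z$ with $\rho<c_2r\le2\rho$. Then $r\le c_1\ell$, so the previous step forces $(t,x)\in\mathcal B_r$. If $\rho(t,x)=0$, then $(t,x)\in\mathcal B_r$ for all small $r$. In both cases
\[
\rho^{-4}\le16c_2^{-4}\sum_{r\in2^\Z}r^{-4}\mathbf 1_{\mathcal B_r}\qquad\text{on }\{\rho<c\ell\}.
\]
Estimate~\eqref{main} now follows from~\eqref{sum} and~\eqref{g}.\qed

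\section{Considering long time means}\label{S:means}

Let $\Omega=(\R/L\Z)^3$ and $f(x)=f_0\Phi(x/L)$. Here $f_0>0$, and $\Phi\neq0$ is a divergence free trigonometric polynomial with period $1$ and zero mean. Let $u$ have zero mean and satisfy Assumption~\ref{A:sol} for every $T>0$. Leray's regularization provides such a solution for all divergence free initial data in $L^2$ with zero mean; see~\cite{CKN82,Lem16}. We write
\[
\overline G\coloneqq\limsup_{T\to\infty}\frac1T\int_1^TG(t)\,\ed t,\qquad\langle g\rangle\coloneqq\overline{L^{-3}\textstyle\int_\Omega g\,\ed x},
\]
and we set $\varepsilon\coloneqq\nu\langle|\nabla u|^2\rangle$ and $\lambda\coloneqq(\nu^3/\varepsilon)^{1/4}$. Integrating~\eqref{LEI} in space shows that $u$ is bounded in $L^2$ for large times and that $\varepsilon$ is finite.

\begin{theorem}\label{T:means}
Suppose that $\lambda\le L$. There is a constant $C_\Phi$, depending only on $\Phi$, such that the following statements hold.
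\begin{enumerate}
\item[(i)] We have $\lambda^{-4}\le\langle\rho^{-4}\rangle\le C_\Phi\lambda^{-4}$.
\item[(ii)] For almost every $t$ there is a partition of $\Omega$ into $\mathcal N(t)$ dyadic cubes, with
\[
\overline{\mathcal N}\le C_\Phi(L/\lambda)^3 .
\]
For each $m\ge1$, let $u_m(t)$ be the function that equals, on each cube, the Taylor polynomial of $u(t)$ of degree $m$ at its center. With gradients taken cube by cube,
\[
\langle|\nabla(u-u_m)|^2\rangle\le C_\Phi16^{-m}\langle|\nabla u|^2\rangle .
\]
\item[(iii)] Let $\sigma(t)\coloneqq\min\{L,\min_x\rho(t,x)\}$. Then $\overline{\sigma^{-1}}\le C_\Phi L^3\lambda^{-4}$. Further, $u(t)\in\D(A^se^{\sigma'A^{1/2}})$ for all $s\ge0$ and $0\le\sigma'<\sigma(t)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) The lower bound is Remark~\ref{R:sharp}. Assumption~\ref{A:force} holds with a length $\ell_f$ such that
\[
\ell_f^{-4}\le C_\Phi\bigl(L^{-4}+f_0L^{-1}\nu^{-2}\bigr).
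\]
As in~\cite{DF02}, we multiply~\eqref{NS} by $f$ and take the long time mean. With $U^2\coloneqq\langle|u|^2\rangle$, this gives $f_0\le C_\Phi(\nu UL^{-2}+U^2L^{-1})$. By Poincar\'e's inequality, $U^2\le\nu^2L^2\lambda^{-4}$. Since $\lambda\le L$, we obtain $\ell_f^{-4}\le C_\Phi\lambda^{-4}$.

Outside the set $\{\rho<c\ell\}$ we have $\rho^{-4}\le c^{-4}((\nu t)^{-2}+\ell_f^{-4})$. Theorem~\ref{T:main} now yields $\langle\rho^{-4}\rangle\le C(\lambda^{-4}+\ell_f^{-4})\le C_\Phi\lambda^{-4}$.

(ii) Let $\rho_L\coloneqq\min\{\rho,L\}$, so that $\langle\rho_L^{-4}\rangle\le C_\Phi\lambda^{-4}$. For almost every $t$, the function $\rho_L(t,\cdot)$ is $1$-Lipschitz and positive. Consider the maximal dyadic subcubes $q$ of $[0,L)^3$ for which $r_q\coloneqq4\diam q\le\inf_q\rho_L$. They form a finite partition. By maximality, $r_q\le\rho_L\le3r_q$ on $q$. Hence $\mathcal N(t)\le C\int\rho_L^{-3}\,\ed x$, and H\"older's inequality gives the bound for $\overline{\mathcal N}$.

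Each point of $q$ is within $r_q/8$ of its center. By~\eqref{rho} and Taylor's formula,
\[
|\nabla(u-u_m)|\le\nu(m+1)8^{-m}r_q^{-2}\le9\nu\,4^{-m}\rho_L^{-2}\qquad\text{on }q .
\]
We square this and take the mean, recalling that $\nu^2\lambda^{-4}=\langle|\nabla u|^2\rangle$.

(iii) We have $\rho_L\le2\sigma$ on a ball of radius $\sigma/2$. Hence $\sigma^{-1}\le C\int\rho_L^{-4}\,\ed x$, which gives the first claim. The second follows from $\|A^{n/2}u\|_2=\|\nabla^nu\|_2\le L^{3/2}\nu\,n!\,\sigma^{-n-1}$.
\end{proof}

\begin{remark}
Let ${\rm Re}\coloneqq UL/\nu\ge1$. The bound $\varepsilon\le C_\Phi U^3/L$ of~\cite{DF02} turns the count in (ii) into $\overline{\mathcal N}\le C_\Phi{\rm Re}^{9/4}$. Statement (iii) recovers the exponent $4$ of~\cite{DT95} for the uniform radius, now with the mean dissipation. It is akin to the time-averaged estimates in~\cite{FGT81}.
\end{remark}

\begin{remark}
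We do not claim that the \emph{uniform} radius of analyticity is of order $\lambda$. By (i), the proportion of space-time where $\rho<\delta\lambda$ is at most $C_\Phi\delta^4$, but singular points are not excluded. Also, the lower bound in (i) refers to the normalized radius~\eqref{rho}. The radius of convergence of the Taylor series may be larger than $\rho$.
\end{remark}

\section{Examples}\label{S:examples}

\subsection{Whole space}
Let $\Omega=\R^3$ and $f=0$, and let $u_0\in L^2$ be divergence free.

\noindent{\bf Checking the assumptions.} Assumption~\ref{A:force} holds with $\ell_f=+\infty$. The solutions constructed by Leray satisfy Assumption~\ref{A:sol} for all $T$. They also satisfy $2\nu\iint|\nabla u|^2\le\|u_0\|_2^2$; see~\cite{CKN82,Lem16}.

\noindent{\bf Conclusion.} With absolute constants,
\[
\iint_{\{\rho<c\sqrt{\nu t}\}}\rho^{-4}\,\ed x\,\ed t\le C\nu^{-3}\|u_0\|_2^2 .
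\]
For $\nu=1$ this gives
\[
\iint_{\{|\nabla^2u|>Ct^{-3/2}\}}|\nabla^2u|^{4/3}\,\ed x\,\ed t\le C\|u_0\|_2^2,
\]
which is the endpoint $q=\frac43$ of the Lorentz space estimates in~\cite{VY21}.

\subsection{Rectangle}
Let $\Omega=\prod_{i=1}^3(0,L_i)$, with the Lions boundary conditions $u\cdot\nnn=0$ and $\omega\times\nnn=0$ on the faces. Let $f$ be a finite combination of Stokes eigenfunctions.

\noindent{\bf Checking the assumptions.} Extend each component $u_i$ as an odd function of $x_i$ and an even function of the other variables. The problem becomes the periodic one, with periods $2L_i$, restricted to this symmetry class. The extended force is a trigonometric polynomial, so Assumption~\ref{A:force} holds. Leray's regularization with a radial mollifier preserves the symmetries. For all initial data of finite energy, it therefore gives a solution whose extension satisfies Assumption~\ref{A:sol}.

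\noindent{\bf Conclusion.} Theorem~\ref{T:main} holds for the extended solution, with $\ell=\min\{\sqrt{\nu t},\ell_f\}$. The estimate is thus valid up to the faces, edges and corners. For a cube, Theorem~\ref{T:means} applies as well.

\subsection{Bounded domains}
Let $\Omega$ be a bounded domain of class $C^2$, with no-slip, Lions or Navier boundary conditions. Let $f$ satisfy Assumption~\ref{A:force}.

\noindent{\bf Checking the assumptions.} Each of these boundary conditions includes $u\cdot\nnn=0$. Hence Assumption~\ref{A:sol} holds for every weak solution in the energy class that is suitable in the interior. This covers strong solutions on their interval of existence.

\noindent{\bf Conclusion.} Theorem~\ref{T:main} and Corollary~\ref{C:der} hold. Let $\lambda$ be defined from the mean of $\nu|\nabla u|^2$ over $(0,T)\times\Omega$, and let $r\le c\ell_f$. At a point where $\rho<r$, either $\rho<c\ell$, or $\dist(x,\Gamma)<r/c$, or $\nu t<r^2/c^2$. Therefore
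\[
\frac{|\{\rho<r\}|}{T|\Omega|}\le C_\Omega\Bigl(\frac{r^4}{\lambda^4}+\frac{r}{\diam\Omega}+\frac{r^2}{\nu T}\Bigr).
\]
The last two terms account for a boundary layer of width of order $r$ and for an initial layer. We make no claim about analyticity up to a curved boundary.

\appendix
\section{Proofs of the auxiliary lemmas}

\subsection{Proof of Lemma~\ref{L:sub}}
Both $H$ and $\p_tH$ are harmonic. So, on compact subsets of $B$, every space derivative of $h$ is bounded, and every space derivative of $\p_th$ lies in $L^{3/2}_tL^\infty_x$. Let $\mathcal L\coloneqq\p_t+u\cdot\nabla-\Delta$. Since $\Delta h=0$ and $(h\cdot\nabla)h=\frac12\nabla|h|^2$, we have
\[
\mathcal Lu=f-\nabla p,\qquad\mathcal Lh=\nabla(\pi-p)+(v\cdot\nabla)h .
\]
Subtracting, we obtain~\eqref{eqv}, because $\diver\Theta=(u\cdot\nabla)v+(v\cdot\nabla)h$.

By the regularity of $h$, its product with a test function is admissible in the weak formulation of~\eqref{NS}. Hence
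\begin{align*}
\mathcal L(u\cdot h)+2\nabla u:\nabla h&=f\cdot h-\diver(ph)+u\cdot\mathcal Lh,\\
\mathcal L\tfrac12|h|^2+|\nabla h|^2&=h\cdot\mathcal Lh .
\end{align*}
We subtract the first identity from~\eqref{LEI} and add the second one. The result is
\[
\mathcal L\tfrac12|v|^2+|\nabla v|^2\le f\cdot v-\diver(pv)-v\cdot\mathcal Lh,
\]
which is~\eqref{LEIv}.\qed

\subsection{Proof of Lemma~\ref{L:frame}}
We apply Lemma~\ref{L:sub} in the cylinders contained in the tube, with $H=\dot X(t)\cdot x$. Then $h=\dot X$ and $\nabla h=0$. Up to a function of time, $\pi=p+\ddot X\cdot(x-X)$. The change of variables $x\mapsto x-X(t)$ is of class $C^1$ in time. It turns $\p_t+u\cdot\nabla$ into $\p_t+v\cdot\nabla$, so~\eqref{eqv} and~\eqref{LEIv} become~\eqref{NS} and~\eqref{LEI} for $(v,\pi)$. The factor $r$ is the usual scaling. Finally, subtracting $b(s)$ from the force and $b(s)\cdot y$ from the pressure changes neither~\eqref{NS} nor~\eqref{LEI}.\qed

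\end{document}
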